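\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]
\newcommand{\Res}{\operatorname{Res}}

\title{\bf Chern numbers of projective bundles and flops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Hirzebruch functional equation for every $n\ge3$ over every
algebraically closed field. This determines the radical of the ideal of
$CP^{n-1}$-bundles in the integral complex cobordism ring. By the same
method we prove that classical flops generate the kernel of the complex
elliptic genus over the integers.
\end{abstract}

\section{Introduction}

Let $\xi$ be a complex vector bundle of rank $n$ over a closed stably
almost complex manifold $B$. The class of its projectivization $P(\xi)$ in
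the complex cobordism ring $\Omega=\Omega^U_*$ is a universal linear
combination of the virtual Chern submanifolds of $\xi$. Feldman~\cite{F}
computed the Chern numbers of these submanifolds in his solution of the
generalized Hirzebruch problem. One can then ask which relations hold among
the Chern numbers of all $P(\xi)$ with a given $n$. A genus $\varphi$ is
called {\it $n$-multiplicative} if
$\varphi(P(\xi))=\varphi(CP^{n-1})\varphi(B)$ for all such $\xi$. For a
complex-valued genus with characteristic series $z/f(z)$ this is the
Hirzebruch functional equation
\begin{equation}\label{HFE}
\sum_{i=1}^n\ \prod_{j\ne i}\frac1{f(z_j-z_i)}=c .
\end{equation}

Ochanine~\cite{O} found his elliptic genus by asking which oriented genera
vanish on projectivizations of even rank. Hirzebruch showed that the
two-parameter Todd genus and the elliptic genera of level dividing $n$
satisfy~(\ref{HFE})~\cite{Hi,HBJ}. Are there any other solutions?
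Buchstaber, Bunkova and Netay classified the complex solutions for
$n\le4$~\cite{BB,BN}, and Bunkova did so for $n=5,6$~\cite{Bu}.
Netay~\cite{Ne} treated all $n$ under the assumption that the solution is a
Krichever genus~\cite{Kr}. As far as we know, the problem was open for
every $n\ge7$. A related question concerns flops. Building on work of
H\"ohn~\cite{Ho}, Totaro~\cite{T} proved that classical flops generate the
kernel of the complex elliptic genus on $\Omega\otimes\mathbb Q$, and
obtained a version for $SU$-bordism after inverting $2$.

We show that for every $n\ge3$ the known solutions and their degenerations
are the only ones, and we do this in every characteristic
(Theorem~\ref{main}). It follows that a manifold has a power cobordant to
some $P(\xi)$ of rank $n$ exactly when its elliptic genera of all levels
$d>1$ dividing $n$ vanish (Theorem~\ref{radical}). We also prove Totaro's
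theorem for $\Omega$ itself, with no prime inverted (Theorem~\ref{flop}).

Both problems are reduced to one construction. We attach to a genus the
space $W$ of Laurent series spanned by the translates of $1/x$ under its
formal group. The functional equations force $W$ to have a large ring of
multipliers, and the spectrum of this ring is a curve on which the formal
group acts. Passing from a space of series to a curve in this way is a
device from the theory of commuting differential operators~\cite{Mu,SW}.

Section 2 introduces $W$. Section 3 contains the classification, and
Section 4 gives examples. Sections 5 and 6 deal with the Chern numbers of
projective bundles and of flops.

\section{The space $W$ and its products}

By Quillen's theorem~\cite{Q}, genera $\varphi:\Omega\to R$ correspond to
formal group laws over the commutative ring $R$. We write the law as
$x\oplus y$ and subtraction as $x\ominus y$. For the universal law put
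$$
H_n=\sum_{i=1}^n\ \prod_{j\ne i}\frac1{x_j\ominus x_i}
=\sum_\lambda e_\lambda\, m_\lambda(x_1,\dots,x_n),\qquad e_\lambda\in\Omega,
$$
where $m_\lambda$ are the monomial symmetric functions. The Gysin formula
for a projective bundle~\cite{Q,BP} says that
$[P(\xi)]=\sum_\lambda e_\lambda[m_\lambda(\xi)]$. Here $[m_\lambda(\xi)]$
is the virtual Chern submanifold dual to $m_\lambda(\xi)\in U^*(B)$.

The classes $[P(\xi)]$ with $\xi$ of rank $n$ form an ideal
$J_n\subset\Omega$. Take for $B$ a product of $n$ projective spaces and for
$\xi$ the sum of their hyperplane bundles. Then $[P(\xi)]$ is a prescribed
coefficient of $H_n$ plus a combination of lower coefficients. Hence the
$e_\lambda$ generate $J_n$. Likewise $\varphi$ is $n$-multiplicative if and
only if $\varphi(H_n)$ is a constant.

Now let $\xi,\eta$ be algebraic bundles of rank two over a smooth
projective variety. The closure in $P((\xi\otimes\eta^*)\oplus\mathcal O)$
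of the tensors of rank at most one has two small resolutions $X_+$, $X_-$,
related by a classical flop~\cite{T}. By the fixed point formula,
$[X_+]-[X_-]$ is obtained by evaluating the power series
\begin{align*}
\Phi={}&\sum_{i=1}^2\frac1{(x_{3-i}\ominus x_i)(x_i\ominus y_1)(x_i\ominus y_2)}\\
&-\sum_{j=1}^2\frac1{(y_j\ominus y_{3-j})(x_1\ominus y_j)(x_2\ominus y_j)}
\end{align*}
on the Chern roots of $\xi$ and $\eta$. The same choice of base shows that
these differences generate the ideal $I$ of coefficients of $\Phi$.

Fix a genus with values in $R$. In $K=R((x))$ put $u=1/x$ and
$v=1/(\ominus x)$. Define the translation $\tau:K\to K[[y]]$ by
$$
\tau(s)=s(x\oplus y)=\sum_{i\ge0}(D_is)\,y^i .
$$
Let $W$ and $W_+$ be the $R$-spans of the $D_iu$ with $i\ge0$ and $i\ge1$
respectively. Define $W^-$ and $W^-_+$ in the same way from $v$. The
substitution $x\mapsto\ominus x$ exchanges $W$ with $W^-$ and $W_+$ with
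$W_+^-$. Since $D_iu=(-1)^ix^{-i-1}+\cdots$, we have
\begin{equation}\label{split}
K=W\oplus R[[x]].
\end{equation}
Associativity of $\oplus$ gives $\tau(W)\subset W[[y]]$. A product of
submodules of $K$ will mean the span of the products of their elements.

\begin{Lemm}\label{prod}
If $\varphi(H_n)$ is a constant $c$, then
$$
(W^-)^{n-2}W^-_+\subset W,\quad v^{n-1}-c\in W,\quad
W^{n-2}W_+\subset W^-,\quad u^{n-1}-c\in W^- .
$$
If $\varphi(\Phi)=0$, then $W^-WW\subset W$.
\end{Lemm}
{\bf Proof.} Put $x_1=x$ and $x_j=\ominus y_j$ for $j\ge2$, and expand in
the $y_j$. The first term of $H_n$ is $\prod_{j\ge2}v(x\oplus y_j)$. Every
other term is $u(x\oplus y_i)$ times a factor independent of $x$. That
factor becomes a power series after multiplication by
$\Delta=\prod_{i<j}(y_i-y_j)$. Thus
$$
\Delta\cdot\Bigl(\prod_{j\ge2}v(x\oplus y_j)-c\Bigr)\in W[[y_2,\dots,y_n]].
$$
Multiplication by $\Delta$ is injective on $(K/W)[[y_2,\dots,y_n]]$, so
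$\Delta$ may be dropped. Taking coefficients gives the first two
assertions, and $x\mapsto\ominus x$ gives the next two.

In $\Phi$ the first term is
$v(x_1\ominus x_2)u(x_1\ominus y_1)u(x_1\ominus y_2)$. Each other term
depends on $x_1$ through a single factor $u(x_1\ominus\cdot)$. The same
argument applies.

\section{Solution of the Hirzebruch equation}

Let $k$ be an algebraically closed field. Let $G$ be $\mathbb G_a$,
$\mathbb G_m$ or an elliptic curve over $k$. Let $\Gamma\subset G$ be a
cyclic subgroup whose order $d$ is invertible in $k$, and let
$\chi:\Gamma\to k^*$ be a faithful character.

\begin{Def}
Suppose that a rational function $u$ on the smooth completion of $G$ has
simple poles at the points of $\Gamma$, has no other poles, and satisfies
$u(z+\gamma)=\chi(\gamma)u(z)$ for $\gamma\in\Gamma$. The group law of $G$
in the coordinate $x=1/u$ defines a genus, which we say has level $d$.
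\end{Def}
There are three types.
\begin{enumerate}
\item[(i)] $d=1$. Either $u=(at-b)/(t-1)$ on $\mathbb G_m$ with $a\ne b$,
or $u=a+1/z$ on $\mathbb G_a$, in which case we put $b=a$. The law is
$(x+y-(a+b)xy)/(1-abxy)$. This is the two-parameter Todd genus.
\item[(ii)] $d>1$ and $u=\lambda t^j/(t^d-1)$ on $\mathbb G_m$, where
$0<j<d$ and $j$ is prime to $d$.
\item[(iii)] $d>1$ and $G$ is elliptic. Over $\mathbb C$ these are
Hirzebruch's elliptic genera of level $d$.
\end{enumerate}

\begin{Th}\label{main}
Let $n\ge3$. A genus $\varphi:\Omega\to k$ is $n$-multiplicative if and
only if it has level $d$ for some divisor $d$ of $n$. The constant
$\varphi(H_n)$ is $0$ if $d>1$, and is $\sum_{i=0}^{n-1}a^ib^{n-1-i}$ if
$d=1$.
\end{Th}
{\bf Proof.} Sufficiency is Hirzebruch's residue argument. Let $\omega$ be
a nonzero invariant differential on $G$, and put $\rho=\Res_0u\omega$. For
general points $z_1,\dots,z_n$ the form $\prod_ju(z_j-z)\,\omega(z)$ is
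$\Gamma$-invariant, because $\chi^n=1$. Its residues on $G$ add up to
$-d\rho H_n$. For types (ii) and (iii) it has no other poles, so $H_n=0$.
For type (i) with $a\ne b$ take $\omega=dt/t$. Then $\rho=a-b$, and the
residues at $0$ and $\infty$ are $a^n$ and $-b^n$. The resulting formula is
polynomial in $a,b$, so it also holds for $a=b$.

Now suppose that $\varphi(H_n)=c$.

\medskip\noindent
{\it Step 1. The ring of multipliers.} Put $A=\{s\in K: sW\subset W\}$. The
translation extends to an automorphism of $K[[y]]$ preserving $W[[y]]$.
Therefore $\tau(A)\subset A[[y]]$.

The space $W^{n-2}W_+$ is infinite-dimensional and lies in $W^-$, where
$W^-_+$ has codimension one. Choose a nonzero $w_0\in W^{n-2}W_+\cap W_+^-$.
Lemma~\ref{prod} gives
\begin{equation}\label{w0}
w_0^{n-2}W^-\subset W,\qquad u^{n-3}(D_ju)W\subset W^-\quad(j\ge1).
\end{equation}
So $s_j=w_0^{n-2}u^{n-3}D_ju$ belongs to $A$, and $A$ contains elements of
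every sufficiently large pole order.

Fix $s\in A$ with a pole of order $m>0$. By~(\ref{split}), $W$ is a free
$k[s]$-module with basis $D_0u,\dots,D_{m-1}u$. As $Au\subset W$, the ring
$A$ is finite over $k[s]$, of rank at most $m$. The rank is exactly $m$,
since the pole orders of elements of $A$ take all values modulo $m$. Hence
the fraction field $L$ of $A$ has degree $m$ over $k(s)$, and
$$
W\subset Lu .
$$
The $x$-adic valuation is a place $\infty$ of $L$ with completion $K$. It
is totally ramified over $s=\infty$, so it is the only pole of $s$. Thus
the elements of $A$ are regular at all other places.

\medskip\noindent
{\it Step 2. A cyclic covering.} We have $w_0\in Lu^{n-1}$, so $s_1\in L$
implies $u^{n(n-2)}\in L$. Let $d$ be the order of $u$ in $K^*/L^*$. It is
invertible in $k$. Indeed, in characteristic $p$ the map $D_1$ is a nonzero
derivation of $L$, so its kernel is $L^p$. If $p$ divided $d$, we would get
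$u^d\in L^p$ and $u^{d/p}\in L$.

Thus $L(u)/L$ is cyclic of degree $d$. Its Galois group $\Gamma$ acts on
$Lu$ by a faithful character $\chi$. Let $C$ be the smooth projective curve
with function field $L(u)$, and let $o\in C$ be the point given by the
inclusion $L(u)\subset K$. The fibre over $\infty$ is the free orbit
$\Gamma o$, and $u$ has a simple pole at each of its points.

We claim that the elements of $W$ are regular at every $z\notin\Gamma o$.
Their pole orders at $z$ are bounded, because $W$ is finitely generated
over $A$. By~(\ref{w0}), $W^-$ lies in $L(u)$ and also has bounded pole
orders at $z$. Let $\mu,\mu^-\ge0$ be the largest pole orders at $z$ in
$W+k$ and $W^-+k$. Lemma~\ref{prod} gives $W^{n-1}\subset W^-+k$ and
$(W^-)^{n-1}\subset W+k$. Hence $(n-1)\mu\le\mu^-$ and $(n-1)\mu^-\le\mu$.
Since $n\ge3$, we get $\mu=0$.

\medskip\noindent
{\it Step 3. The group.} The ring $\mathcal O(C\setminus\Gamma o)$ is
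finite over $k[u]$, so it is the normalization of $A[W]$. We use
Seidenberg's theorem~\cite{Se}: a higher derivation of a Noetherian domain
preserves its normalization. As $\tau$ preserves $A[W]$, it preserves
$\mathcal O(C\setminus\Gamma o)$. It also preserves the local ring
$L(u)\cap k[[x]]$ of $o$. It preserves each eigenspace $Lu^j$, so it
commutes with $\Gamma$, and therefore preserves the local rings of all
points of $\Gamma o$.

Consequently the formal group acts on $C$. The vector field $D_1$ is
regular and does not vanish at $o$, so $C$ has genus at most one. The
identity component of $\operatorname{Aut}C$ is then $PGL_2$ or the group of
translations of $C$. Let $G$ be the Zariski closure in it of the image of
the formal group. This is a smooth connected commutative group of positive
dimension. So $G$ is the group of translations, or a conjugate of
$\mathbb G_m$ or $\mathbb G_a$ in $PGL_2$.

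The point $o$ is not fixed, and we identify its orbit with $G$. Since
$\tau(x)|_{x=0}=y$, the formal group is the completion of $G$ at $o$, with
coordinate $x=1/u$. The group $\Gamma$ commutes with $G$, so it acts by
translations. By Step 2, $\varphi$ has level $d$.

\medskip\noindent
{\it Step 4. The level.} Translation by $\gamma\in\Gamma$ multiplies
$v(z)=u(-z)$ by $\chi(\gamma)^{-1}$, and multiplies elements of $W$ by
$\chi(\gamma)$. As $v^{n-1}-c\in W$, we have
$$
\chi(\gamma)^{1-n}v^{n-1}-c=\chi(\gamma)(v^{n-1}-c).
$$
The function $v^{n-1}$ is not constant. Hence $\chi^n=1$, and $d$ divides
$n$.

\begin{Rem}
For $n=2$ equation~(\ref{HFE}) holds for every odd series $f$, so the
hypothesis $n\ge3$ is needed.
\end{Rem}

\section{Examples}

Over $\mathbb C$ we may write $u=1/f(z)$ in a flat coordinate $z$.
Theorem~\ref{main} then takes the following form.

\begin{Cor}
Let $n\ge3$. The formal solutions $f=z+\cdots\in\mathbb C[[z]]$
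of~(\ref{HFE}) are:
\begin{enumerate}
\item[\rm(i)] $f=(e^{az}-e^{bz})/(ae^{az}-be^{bz})$, including the limit
$z/(1+az)$ for $a=b$;
\item[\rm(ii)] $f=e^{-j\lambda z/n}(e^{\lambda z}-1)/\lambda$, with
$\lambda\ne0$ and $j=1,\dots,n-1$;
\item[\rm(iii)] the elliptic functions of level $d$, with $d>1$ dividing $n$.
\end{enumerate}
In particular, every formal solution converges.
\end{Cor}

The next example shows that any single even rank $n\ge4$ characterizes
Ochanine's genus.

\begin{Cor}
Let a complex-valued genus of oriented manifolds be $n$-multiplicative for
some $n\ge3$. If $n$ is odd, it is a rescaled signature. If $n$ is even, it
is an Ochanine elliptic genus, possibly degenerate.
\end{Cor}
{\bf Proof.} Here $u(-z)=-u(z)$, so $\chi^2=1$. If $d=1$, then $a=-b$ and
$f=a^{-1}\tanh az$. The case $d=2$ requires $n$ to be even and gives
Ochanine's genus.

\begin{Cor}
In characteristic $p$, the formal group of an $n$-multiplicative genus with
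$n\ge3$ has height $1$, $2$ or $\infty$.
\end{Cor}
{\bf Proof.} It is the completion of a one-dimensional algebraic group.

\section{Chern numbers of projective bundles}

For $n\ge3$ let $I_n\subset\Omega$ be the common kernel of the complex
elliptic genera of all levels $d>1$ dividing $n$. It is a homogeneous
radical ideal containing $J_n$.

\begin{Th}\label{radical}
The radical of $J_n$ in the integral ring $\Omega$ is $I_n$.
\end{Th}
{\bf Proof.} Let $\alpha\in I_n$ be homogeneous. We must show that
$\varphi(\alpha)=0$ for every genus $\varphi$ which kills $J_n$ and takes
values in an algebraically closed field $k$. Theorem~\ref{main} lists these
genera.

First we reduce to $k=\mathbb C$. For types (ii) and (iii) in
characteristic $p$, the data $(G,\Gamma,\chi,u)$ lift to the Witt vectors
of $k$. Indeed, $\Gamma$ is \'etale, and the functions with character
$\chi$ and the allowed poles form a free module of rank one. So $\varphi$
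is the reduction of a genus of the same type in characteristic zero. The
latter is defined over a finitely generated field, which embeds in
$\mathbb C$. For type (i) the constant is $\prod(a-\zeta b)$, the product
over the $n$-th roots of unity $\zeta\ne1$. So $\varphi$ factors through
the Todd genus with $a=\zeta b$ over $\mathbb Z[\zeta][b]$ for one such
$\zeta$.

It remains to see that the complex genera of types (i) and (ii) which kill
$J_n$ are limits of elliptic ones. Put $t=e^z$ and
$$
\theta(t)=(t-1)\prod_{m\ge1}(1-q^mt)(1-q^m/t),\qquad
\theta(qt)=-t^{-1}\theta(t).
$$
If $\zeta$ has order $d$ and $\kappa=j/d\in(0,1)$ is in lowest terms, then
$\theta(\zeta t)/\theta(t)$ and $t^\kappa\theta(q^\kappa t)/\theta(t)$ are
functions $u$ of type (iii) and level $d$. As $q\to0$ they tend to
$(\zeta t-1)/(t-1)$ and $-t^\kappa/(t-1)$. Up to scaling, which preserves
the vanishing on $\alpha$, these are all the required functions.

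\begin{Rem}
The radical cannot be omitted. For $n\ge7$ the ideal $J_n$ is zero in
complex dimension $5$. The ideal $I_n$ is not, because it contains the
kernel of the Krichever--H\"ohn genus~\cite{Ho,T}.
\end{Rem}

The two ideals are nevertheless close. In complex dimension $m$, all but a
bounded number of the independent linear relations among the Chern numbers
of $CP^{n-1}$-bundles come from elliptic genera.

\begin{Th}\label{linear}
For fixed $n\ge3$, the rank of $I_n/J_n$ in complex dimension $m$ is
bounded independently of $m$.
\end{Th}
{\bf Proof.} Put $\mathcal R=(\Omega/J_n)\otimes\mathbb C$. The Milnor
number $s_m$ of the bundle $P(\mathcal O(1)\oplus\mathcal O^{n-1})$ over
$CP^{m-n+1}$ is $\binom{m-1}{n-2}+(-1)^{m-n+1}(n-1)$. It is nonzero for
$m>n$, so $\mathcal R$ is finitely generated. Its nilradical is
$(I_n/J_n)\otimes\mathbb C$. The points of types (i) and (ii) lie on
finitely many curves. So it suffices to show that
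$\operatorname{Spec}\mathcal R$ is smooth at the points of type (iii): a
finitely generated graded module with support of dimension at most one has
bounded Hilbert function. These points move in two-parameter families, so
we need only bound the dimension of the tangent space by two.

Use the flat coordinate, and write $g=1/f$ for the given solution. It has
simple poles on a lattice $\Lambda$ and one simple zero modulo $\Lambda$.
The space $W$ is spanned by the derivatives of $g$. By~(\ref{split}) and
Liouville's theorem, it consists of all meromorphic functions with the
multipliers of $g$ and no poles outside $\Lambda$. Hence
$A=\mathbb C[\wp,\wp']$.

A tangent vector is a solution $g_\epsilon=g+\epsilon h$ with $c=0$, where
$\epsilon^2=0$ and $h\in\mathbb C[[z]]$. Let $W_\epsilon$ and $A_\epsilon$
be its space and ring of multipliers. Both are stable under $d/dz$, and
$A_\epsilon\cap\epsilon\,\mathbb C((z))=\epsilon A$. Lemma~\ref{prod} gives
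$W_\epsilon^N\subset A_\epsilon$ for $N=n(n-2)$. So the image of
$A_\epsilon$ in $A$ has finite codimension. Its conductor is a nonzero
ideal of $A$ stable under the nowhere vanishing vector field $d/dz$, and is
therefore the unit ideal. Thus $A_\epsilon\to A$ is onto.

There is a unique $X=\wp+\epsilon\sigma\in A_\epsilon$ with
$\sigma=\beta/z+O(z)$, and $\sigma$ depends linearly on $h$. Substituting
$X$ in $X''-6X^2+g_2/2$ and in $X'^2-4X^3+g_2X+g_3$ shows that
$$
\sigma''-12\wp\sigma\in A,\qquad \psi:=\wp'\sigma'-\wp''\sigma\in A .
$$
By its polar part, the first element is $5\beta\wp'+\delta$ with $\delta$
constant. Hence $\psi'=5\beta\wp'^2+\delta\wp'$. But
$$
5\wp'^2-2(\wp\wp')'=-2g_2\wp-3g_3
$$
is nonzero and has pole order at most two, so it is not the derivative of
an element of $A$. Therefore $\beta=0$ and $\psi\in\mathbb C\wp+\mathbb C$.
Moreover $\psi=0$ forces $\sigma\in\mathbb C\wp'$, that is, $\sigma=0$. So
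$\sigma$ lies in a space of dimension at most two.

Finally suppose $\sigma=0$. Then $A_\epsilon=A+\epsilon A$, so $g^{N-1}h$
and $(g')^{N-1}h'$ lie in $A$. The first inclusion shows that $h/g$ is
elliptic, with a pole at most at the zero of $g$. The second shows that $h$
is regular there. Thus $h/g$ has at most one simple pole and is constant.
It vanishes at $z=0$, so $h=0$.

\section{Chern numbers of flops}

The Krichever genera~\cite{Kr} are given by
$$
\frac1{f(\ell)}=e^{\kappa\ell}\,\frac{\sigma(\ell+P)}{\sigma(\ell)\sigma(P)},
$$
where $\sigma$ now denotes the Weierstrass sigma function. They depend on
four parameters: the lattice, $P$ and $\kappa$. Together they form the
complex elliptic genus, which is invariant under classical flops~\cite{T}.

\begin{Th}\label{flop}
A class $\alpha\in\Omega$ has vanishing complex elliptic genus if and only
if it is an integral linear combination of differences of smooth projective
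varieties related by a classical flop.
\end{Th}
{\bf Proof.} Smooth projective varieties generate $\Omega$ additively, so
these combinations form an ideal containing $I$. It suffices to show that
$\varphi(\alpha)=0$ whenever $\alpha$ has vanishing elliptic genus and
$\varphi:\Omega\to R$ kills $I$. Here $R$ is any commutative ring. We will
factor $\varphi$ through a torsion-free ring.

\medskip\noindent
{\it Step 1. A cubic.} Put $D=D_1$ and $\omega=dx/Dx$. For every genus,
\begin{equation}\label{res}
\Res(WW^-\omega)=0 .
\end{equation}
As $\Omega$ is torsion-free, this can be checked rationally in a flat
coordinate $\ell$, where $u=g(\ell)=1/\ell+\sum_{i\ge0}g_i\ell^i$.
Integration by parts reduces it to
$\Res g^{(i)}(\ell)g(-\ell)\,d\ell=i!\,g_i-i!\,g_i=0$.

By Lemma~\ref{prod}, $A_0=R+WW^-$ is a ring of multipliers of $W$. An
element of $A_0$ with pole order at most one has no pole, by~(\ref{res}).
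It is then constant: after its constant term is subtracted, its product
with $u$ lies in $W\cap R[[x]]=0$.

If $x\oplus y=x+y+\nu xy+\cdots$, then
$$
v=-x^{-1}-\nu+\cdots,\quad Du=-x^{-2}-\nu x^{-1}+\cdots,\quad
Dv=x^{-2}+\nu x^{-1}+\cdots .
$$
Put $X=-uv=x^{-2}+\nu x^{-1}+\cdots$ and $Y=-vDu=-x^{-3}+\cdots$. The
elements $uDv+Y$ and $DuDv+X^2$ of $A_0$ have pole order at most two. So
there are $a_1,\dots,a_4\in R$ with
$$
uDv+Y=-a_1X-a_3,\qquad DuDv+X^2=-a_2X-a_4 .
$$
Since $Y\cdot uDv=X\cdot DuDv$, we obtain
\begin{equation}\label{cubic}
Y^2+a_1XY+a_3Y=X^3+a_2X^2+a_4X .
\end{equation}

Use the coordinate $z=-X/Y=x/Dx$. Call a series {\it universal} if it is
the specialization of a fixed series over $S=\mathbb Z[a_1,a_2,a_3,a_4]$.
By~(\ref{cubic}), $X$ and $Y$ are universal Laurent series in $z$. So is
$Dz$. Indeed, the monomials $X^iY^j$ have all pole orders $\ge2$ with
leading coefficients $\pm1$, and the conditions $\Res(X^iY^j\,dz/Dz)=0$
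determine the coefficients of $1/Dz$ one after another.

\medskip\noindent
{\it Step 2. An addition formula.} We claim that
\begin{equation}\label{add}
u(x\oplus y)\bigl(X(x)-X(y)\bigr)=u(x)Du(y)-Du(x)u(y).
\end{equation}
Formal groups of this shape were introduced by Buchstaber~\cite{B}. Since
$X(\ominus x)=X(x)$, both sides lie in $x^{-2}y^{-2}R[[x,y]]$. Their
coefficients at all powers of $y$ lie in $W$, because $XW\subset W$. Both
have polar part $u(y)(x^{-2}+\nu x^{-1})+Du(y)x^{-1}$ in $x$.
Now~(\ref{split}) proves the claim.

Write $x=z\,e(z)$, and let $z_1,z_2,z_3$ be the values of $z$ at
$x,y,x\oplus y$. The series
$$
N=z_1z_2\,\frac{X(z_1)-X(z_2)}{1/z_1-1/z_2}=z_1+z_2+\cdots
$$
is a universal power series. As $Du/u=-1/z$, formula~(\ref{add}) becomes
$$
x\oplus y=e(z_1)e(z_2)N .
$$
Take the logarithmic derivative with respect to $D$ in the first variable.
Since $Dx/x=1/z$, this gives $1/z_3=(1-Dz_1)/z_1+DN/N$. Therefore
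\begin{equation}\label{cocycle}
z_3=F(z_1,z_2),\qquad e(z_1)e(z_2)=\gamma(z_1,z_2)\,e\bigl(F(z_1,z_2)\bigr),
\end{equation}
where $\gamma=\bigl(DN+N(1-Dz_1)/z_1\bigr)^{-1}$ and $F=\gamma N$ are
universal power series, with $\gamma(0,0)=1$.

\medskip\noindent
{\it Step 3. A torsion-free ring.} Over $\mathbb C$ a genus killing $I$ is
determined by its $a_i$, through $Dz$ and $Dx/x=1/z$. The Krichever genera
depend effectively on four parameters, so their $a_i$ form a Zariski dense
subset $Z\subset\mathbb C^4$. At the points of $Z$,
equations~(\ref{cocycle}) show that $F$ is a commutative formal group law
and that $\gamma$ is a normalized symmetric multiplicative $2$-cocycle on
it. By density these identities hold over $S$.

Let $T$ be the free $S$-module with basis $\beta_0,\beta_1,\dots$, and put
$E(z)=\sum_i\beta_iz^i$. Define the products $\beta_i\beta_j$ by comparing
coefficients in
$$
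E(z_1)E(z_2)=\gamma(z_1,z_2)\,E\bigl(F(z_1,z_2)\bigr).
$$
The identities just proved make $T$ a commutative associative ring with
unit $\beta_0$. The power $\beta_1^i$ equals $i!\,\beta_i$ plus an
$S$-combination of earlier basis elements. So $T$ embeds in the polynomial
ring $T\otimes\mathbb Q=(S\otimes\mathbb Q)[\beta_1]$. The law $F$, written
in the coordinate $x=zE(z)$, defines a genus $\varphi_T:\Omega\to T$.
By~(\ref{cocycle}), $\varphi$ factors through $\varphi_T$.

Consider a complex point of $\operatorname{Spec}T$ lying over $Z$. There
$E$ and the series $e$ of a Krichever genus both satisfy~(\ref{cocycle}).
Their ratio is a character of the formal group, that is, an exponential in
the flat coordinate. So the genus at this point is again a Krichever genus,
and it kills $\alpha$. Such points are Zariski dense. Hence
$\varphi_T(\alpha)=0$ and $\varphi(\alpha)=0$.

\medskip
In particular, the quotient of $\Omega$ by flops has no torsion. Recall
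that $K$-equivalent smooth projective varieties, such as birational smooth
minimal models, have the same complex elliptic genus~\cite{BL,W}. We obtain
the integral form of a theorem of Wang~\cite{W}.

\begin{Cor}
The difference of two $K$-equivalent smooth projective varieties is
cobordant to an integral combination of classical flops. Consequently,
every linear congruence for Chern numbers that holds between the two sides
of all classical flops holds between all $K$-equivalent varieties.
\end{Cor}

\section*{Conclusion}

For flops we have determined the ideal exactly. For projective bundles we
have determined its radical, and the ideal itself only up to bounded rank
in each dimension. The structure of the nilpotent part $I_n/J_n$ remains
open.

Lemma~\ref{prod} depends on the fact that all fixed points but one
contribute terms linear in $W$. This fails for other Grassmannians, and it
would be interesting to find the multiplicative genera for those fibres.

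\end{document}
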